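\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb,euscript}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem*{Thm*}{Theorem}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\newcommand{\Ceul}{\EuScript{C}}
\newcommand{\Oeul}{\EuScript{O}}
\newcommand{\Peul}{\EuScript{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\sm}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\begin{document}

\title[The exact number of factors]{The exact number of factors in the unipotent factorization of holomorphic mappings into $\SL_n(\C)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

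\begin{abstract}
We determine, for all $n$ and $m$, the number of unitriangular matrices needed to factor the null-homotopic holomorphic maps from $m$-dimensional reduced Stein spaces into $\SL_n(\C)$. It equals the corresponding number for continuous maps from $m$-dimensional normal spaces.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Over a field, every matrix of determinant one is a product of four unitriangular matrices. When the matrix depends on parameters, and the factors have to depend on them in the same way, more factors may be needed. By a \emph{factorization of length $N$} of a map $f\colon X\to\SL_n(\C)$ we mean an identity
$$f(x)=u_1(x)u_2(x)\cdots u_N(x),$$
where $u_j$ is lower unitriangular for odd $j$ and upper unitriangular for even $j$. A map with a continuous factorization is null-homotopic. The converse is due to Vaserstein \cite{Vas} in the continuous case. In the holomorphic case, where the question was raised by Gromov \cite{Gro}, it is due to Ivarsson and Kutzschebauch \cite{IK1}.

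\begin{Thm*}
A null-homotopic continuous map from a finite dimensional normal space into $\SL_n(\C)$ has a continuous factorization. A null-homotopic holomorphic map from a finite dimensional reduced Stein space into $\SL_n(\C)$ has a holomorphic factorization. In both cases the length is bounded in terms of $n$ and the dimension.
\end{Thm*}

We use the notation of \cite{IK2} for the optimal lengths. The number $K(n,m,\Ceul)$ refers to continuous maps on normal spaces of covering dimension $m$, and $K(n,m,\Oeul)$ to holomorphic maps on reduced Stein spaces of complex dimension $m$. The number $K(n,m,\Ceul,\Oeul)$ refers to continuous factorizations of the latter maps. Ivarsson and Kutzschebauch \cite{IK2} proved
$$K(2,m,\Oeul)\le 2+K(2,m,\Ceul,\Oeul),\qquad K(2,1,\Oeul)=4,\qquad K(2,2,\Oeul)=5 .$$

Later work is surveyed in \cite{HK}. For $m=1$ the function rings have Bass stable rank one and all three numbers equal $4$, see \cite{Bru,VSS} and \cite[Section 2.2]{HK}. For $m=2$ one has $4\le K(n,2,\Oeul)\le5$, and $K(2,2,\Ceul,\Oeul)=5$ \cite{Bru,HKS}. The inequality $K(2,2,\Ceul)\ge5$ is proved in \cite{HK}. Leiterer \cite{Lei} studies continuous maps on $\R^2$ and shows that this inequality already holds on every normal space containing a disc. Dennis and Vaserstein \cite{DV} showed that $K(n,m,\Ceul)\le6$ when $n$ is large compared with $m$. The work of Phillips \cite{Ph1,Ph2} gives lower bounds of order $m/n^2$; in \cite{HK} this takes the form $K(n,m,\Ceul)\ge\lfloor (m-2)/(n^2-1)\rfloor-1$. To our knowledge no exact value was known for $m\ge3$, and no explicit upper bound for $K(2,3,\Oeul)$.

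We compute all of these numbers. Put
$$k(n,m)=4+\left\lfloor\frac{2\lfloor m/2\rfloor}{n-1}\right\rfloor,$$
with the two exceptions $k(2,2)=5$ and $k(3,2)=4$.

\begin{Thm*}[see Theorems \ref{upper} and \ref{lower}]
For all $n\ge2$ and $m\ge1$,
$$K(n,m,\Oeul)=K(n,m,\Ceul,\Oeul)=K(n,m,\Ceul)=k(n,m).$$
\end{Thm*}

Thus the additive constant $2$ in the first inequality of \cite{IK2} can be dropped, for matrices of every size. Four factors suffice as soon as $n\ge2\lfloor m/2\rfloor+2$. For a single map, the comparison theorem of \cite{IK2} also extends to all $n$ (Corollary \ref{plus2}).

For even $m\ge4$ the theorem gives $K(2,m,\Oeul)=m+4$. Our second result shows that this value is only attained on reducible spaces. It also gives the optimal number for $\SL_2(\C)$ in Gromov's original setting $X=\C^m$.

\begin{Thm*}[see Theorem \ref{sl2}]
Every null-homotopic holomorphic map from an irreducible Stein space of dimension $m\ge1$ into $\SL_2(\C)$ has a holomorphic factorization of length $m+3$. There is a polynomial map $\C^m\to\SL_2(\C)$ without a continuous factorization of length $m+2$.
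\end{Thm*}

For odd $m$ and every $n$, the value $k(n,m)$ is attained on a convex domain in $\C^m$ (Remark \ref{convex}). If $n\ge3$, $m$ is even and only Stein manifolds are allowed, the optimal length is therefore $k(n,m-1)$ or $k(n,m)$. When these two numbers differ we do not decide between them.

\section{The product mapping and its sprays}

\subsection{Overview of the proof}

As in \cite{IK1,IK2}, a factorization of $f$ is a lift through the product mapping $\Phi_N$, and the Oka principle turns a continuous lift that avoids the critical points into a holomorphic one. In this section we construct the required sprays for every $n$.

The main step is in Section \ref{s:top}. After a small subvariety is removed, the fibers of $\Phi_N$ approximate the loop space of $\SL_n(\C)$ up to dimension about $(N-3)(n-1)$. In Section \ref{s:upper} this is combined with obstruction theory to produce the continuous lift, without using Vaserstein's theorem. In Section \ref{s:ex} we exhibit a cohomology class of the loop space that vanishes on a fiber, and deduce that the bound is optimal.

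\subsection{The mapping $\Phi_N$}

Let $G=\SL_n(\C)$. Let $T$, $U^\pm$ and $B^\pm$ be its diagonal, unitriangular and triangular subgroups. Put $U_j=U^-$ for odd $j$ and $U_j=U^+$ for even $j$. We fix $N\ge4$ and define
$$\Phi=\Phi_N\colon A=U_1\times\dots\times U_N\to G,\qquad \Phi(u)=u_1\cdots u_N .$$
We call $u_2,\dots,u_{N-1}$ the \emph{middle factors}. For $J\subset[n]=\{1,\dots,n\}$ let $V_J$ be the span of the basis vectors $e_b$, $b\in J$. We need two Zariski open sets $A^\circ\subset A^\reg\subset A$.
\begin{itemize}
\item $u\in A^\reg$ if there is no $J$ with $n\in J\ne[n]$ such that all middle factors preserve both $V_J$ and $V_{[n]\setminus J}$.
\item $u\in A^\circ$ if there is no $J$ with $n\in J\neq[n]$ such that all middle factors preserve $V_J$.
\end{itemize}
The fibers of $\Phi$ over $g$ in these three spaces are $F_g^\circ\subset F_g^\reg\subset F_g$. Everything is equivariant under $U_1\times U_N$, acting on the outer factors. By the Bruhat decomposition it is therefore enough to study the fibers over monomial matrices.

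\begin{Lem}
The mapping $\Phi$ is a submersion on $A^\reg$.
\end{Lem}
\begin{proof}
We may assume $u_1=I$. The image of the differential, translated to $\mathfrak{sl}_n$, is $\sum_j\operatorname{Ad}(u_1\cdots u_{j-1})\mathfrak u_j$. Let $\xi\in\mathfrak{sl}_n$ be orthogonal to it for the trace form. The terms $j=1,2$ show that $\xi$ is diagonal. Suppose that $\xi$ commutes with $u_2,\dots,u_{j-1}$, where $j\le N-1$. Then $\operatorname{Ad}(u_j^{-1})\xi$ lies in $\xi+\mathfrak u_j$ and is orthogonal to $\mathfrak u_{j+1}$, so it equals $\xi$. Hence all middle factors preserve the eigenspaces of $\xi$, and $\xi=0$.
\end{proof}

\subsection{Coordinates on the fibers}

We use the standard coordinates from the theory of braid varieties. The operation of opening a crossing is taken from that theory, see \cite{CGGS}.

Let $x_i(z)$, $x_{-i}(z)$, $b_i(z)$ be the matrices obtained by placing $\sm1z01$, $\sm10z1$, $\sm z{-1}10$ in rows and columns $i,i+1$ of the identity. For a word $\beta=(i_1,\dots,i_M)$ and $z\in\C^\beta=\C^M$ put
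$$P_\beta(z)=b_{i_1}(z_1)\cdots b_{i_M}(z_M).$$
The \emph{root} $\gamma_k$ of the position $k$ is the image of the simple root $\alpha_{i_k}$ under the monomial matrix $b_{i_1}(0)\cdots b_{i_{k-1}}(0)$. In terms of root subgroups,
$$P_\beta(z)=x_{\gamma_1}(\pm z_1)\cdots x_{\gamma_M}(\pm z_M)P_\beta(0).$$
If $\gamma_k=\varepsilon_a-\varepsilon_b$, we say that $k$ \emph{leaves} $J$ when $b\in J$, $a\notin J$, and \emph{enters} $J$ when $a\in J$, $b\notin J$. For $e\le\infty$ put
$$L(J,e)=\{z: z_k=0\text{ for all }k<e\text{ that leave }J\}.$$

Let $\beta_N$ consist of $N-2$ copies of a reduced word for the longest permutation. The roots in the successive copies are alternately all positive and all negative roots. So $\C^{\beta_N}$ is identified with the space of middle factors, and
$$P_{\beta_N}(z)=u_2\cdots u_{N-1}P_{\beta_N}(0),\qquad U_N=P_{\beta_N}(0)\,U^+P_{\beta_N}(0)^{-1}.$$
The middle factors preserve $V_J$ exactly when $z\in L(J,\infty)$.

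For $v\in U^+$ one has $vb_i(z)\in b_i(z+v_{i,i+1})U^+$, and for $v\in U^-$ one has $b_i(z)v\in U^-b_i(z-v_{i+1,i})$. Moving triangular matrices through the product in this way defines algebraic actions of $B^+$ and $B^-$ on $\C^\beta$ with
$$vP_\beta(z)\in P_\beta(v\cdot z)B^+,\qquad P_\beta(z)v\in B^-P_\beta(z\cdot v),$$
respectively. For unipotent $v$ these relations hold with $U^\pm$ in place of $B^\pm$. The torus acts by $(t\cdot z)_k=\gamma_k(t)z_k$.

Fix a position $p$, put $i=i_p$, and write $z=(z^-,\zeta,z^+)$ with $\zeta=z_p$. Let $\beta'$ be $\beta$ with this letter deleted; the other positions keep their names. For $\zeta\ne0$ we have $b_i(\zeta)=x_{-i}(1/\zeta)\alpha_i^\vee(\zeta)x_i(-1/\zeta)$. Therefore
\begin{equation}\label{open}
P_\beta(z)\in U^-\gamma_p^\vee(\zeta)P_{\beta'}(z')U^+,
\end{equation}
where
$$z'=\bigl(\gamma_p^\vee(\zeta)^{-1}\cdot(z^-\cdot x_{-i}(1/\zeta)),\ x_i(-1/\zeta)\cdot z^+\bigr).$$
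The map $z\mapsto(\zeta,z')$ is an isomorphism $\{z_p\ne0\}\to\C^*\times\C^{\beta'}$. We call it \emph{opening} at $p$.

\begin{Lem}\label{keep}
\textup{(a)} If $p$ neither leaves nor enters $J$, and $e>p$, then $z\in L(J,e)$ if and only if $z'\in L(J,e)$.

\textup{(b)} If $p$ leaves $J$, then $z\in L(J,p)$ if and only if $z'\in L(J,p)$. For such $z$, and for every $k<p$ that does not enter $J$, we have $z_k=0$ if and only if $z'_k=0$.
\end{Lem}
\begin{proof}
By construction $z'_k$ is a power of $\zeta$ times $z_k+R_k$. Here $R_k$ is a polynomial in $1/\zeta$ and in the coordinates strictly between $k$ and $p$. It is divisible by $1/\zeta$ and has $T$-weight $\gamma_k$. The roots before $p$ are the same in $\beta$ and $\beta'$, and those after $p$ are reflected in $\gamma_p$.

Give $z_k$ degree $1$, $-1$ or $0$ according as $k$ leaves $J$, enters $J$, or does neither. Then $R_k$ is homogeneous of the same degree as $z_k$. In (a), $1/\zeta$ has degree $0$ and the reflection preserves degrees. So if $k$ leaves $J$, each monomial of $R_k$ contains a coordinate that leaves $J$. In (b), $1/\zeta$ has degree $-1$, so the same is true whenever $k$ does not enter $J$. Both claims follow by induction on $|k-p|$.
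\end{proof}

For $\emptyset\ne H\subset[n]$ let $T_H\subset T$ be the subtorus with diagonal entries $1$ outside $H$. Let $Z^\circ(\beta,H)$ be the complement in $\C^\beta$ of all $L(J,\infty)$ with $H\subset J\ne[n]$. Let $Z^\reg(\beta,H)$ be the complement of all $L(J,\infty)\cap L([n]\setminus J,\infty)$ with $H\subset J\neq[n]$. For $\beta=\beta_N$ and $H=\{n\}$ these sets correspond to $A^\circ$ and $A^\reg$.

A subvariety of $T_H\times\C^\beta$ is \emph{split} if it is isomorphic to $T\times R$, with $R$ locally closed in some $\C^{\beta''}$, in such a way that corresponding points $(t,z)$ and $(t'',z'')$ satisfy $tP_\beta(z)\in U^-t''P_{\beta''}(z'')U^+$.

\begin{Lem}\label{split}
\textup{(a)} $T_H\times Z^\reg(\beta,H)$ is covered by split Zariski open subsets with $R=\C^{\beta''}$.

\textup{(b)} Let $L$ be an intersection of subspaces $L(J,e)$ with $J\subset H$. Then the variety $T_H\times(L\cap Z^\circ(\beta,H))$ has a finite filtration by closed subvarieties whose successive differences are split.
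\end{Lem}
\begin{proof}
We use descending induction on $|H|$, the case $H=[n]$ being trivial. If $p$ leaves or enters $H$, let $H'$ be the union of $H$ and the two indices of $\gamma_p$. Then $(t,\zeta)\mapsto t\gamma_p^\vee(\zeta)$ is an isomorphism $T_H\times\C^*\to T_{H'}$.

(a) A point of $Z^\reg(\beta,H)$ has $z_p\ne0$ for some such $p$. On $\{z_p\neq0\}$ the conditions for the sets $J\not\supset H'$ hold automatically. By Lemma \ref{keep}(a), opening identifies $Z^\reg(\beta,H)\cap\{z_p\ne0\}$ with $\C^*\times Z^\reg(\beta',H')$. Now use \eqref{open} and the induction hypothesis.

(b) Filter by the first position $p$ that leaves $H$ and has $z_p\ne0$. The corresponding piece is $L\cap L(H,p)\cap Z^\circ(\beta,H)\cap\{z_p\ne0\}$; assume that it is not empty. Consider one of the conditions $L(J,e)$ defining $L$. If $e>p$, then $p$ does not leave $J$ since $z_p\ne0$, and it does not enter $J$ since $J\subset H$. So Lemma \ref{keep}(a) applies. If $e\le p$, then Lemma \ref{keep}(b) for the set $H$ applies, since a position leaving $J$ does not enter $H$. Hence opening identifies the piece with $\C^*\times(L'\cap Z^\circ(\beta',H'))$, where $L'\subset\C^{\beta'}$ is given by the same conditions as $L\cap L(H,p)$. The induction hypothesis applies to $L'$.
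\end{proof}

For a permutation $w$ with monomial representative $\dot w\in G$ put
$$S_w=U^-T\dot wU^+,\qquad W(\beta,w)=P_\beta^{-1}(S_w).$$
The map $z\mapsto P_\beta(z)B^+$ is $B^+$-equivariant, hence transversal to the $B^-$-orbits in $G/B^+$. So $W(\beta,w)$ is smooth, of codimension equal to the length of $w$. Let $\nu\colon W(\beta,w)\to T\dot w$ be the monomial part of $P_\beta$. We have $S_w\cong(U^-\cap\dot wU^-\dot w^{-1})\times T\dot w\times U^+$. By equivariance, the restriction of $\Phi\cdot P_{\beta_N}(0)$ over $S_w$ is isomorphic, for suitable $a$ and $b$, to
\begin{equation}\label{model}
\C^a\times\C^b\times W(\beta_N,w)\to\C^a\times T\dot w,\qquad(x,x',z)\mapsto(x,\nu(z)).
\end{equation}
On a split set we have $\nu(z)=t''\nu(z'')$. Taking $\nu$ as a coordinate in place of $t''$, we obtain:
\begin{equation}\label{proj}
\text{on a split set, $\nu$ is the projection }T\dot w\times(R\cap W(\beta'',w))\to T\dot w .
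\end{equation}

\subsection{Stratified sprays associated with $\Phi_N$}

A \emph{spray} for a submersion $Z\to S$ will mean a holomorphic map $s\colon Z\times\C^k\to Z$ over $S$ such that $s(z,0)=z$ and $s(z,\cdot)$ is submersive at $0$ onto the fiber through $z$. We use the following Oka principle of Gromov and Forstneri\v c \cite{Gro,For}, in the form used in \cite{IK2}.

\begin{Thm}\label{oka}
Let $Z\to X$ be a holomorphic submersion onto a reduced Stein space. Suppose that $X$ has a finite filtration by closed subvarieties with smooth differences, over each component of which there is a spray. Then every continuous section is homotopic to a holomorphic one. The homotopy may be kept fixed on a closed subvariety on which the section is already holomorphic.
\end{Thm}

By a \emph{partial field} on a smooth variety we mean an algebraic vector field that is defined and $\C$-complete on some Zariski open subset.

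\begin{Lem}\label{fields}
Every tangent space of $W(\beta,w)$ is spanned by partial fields.
\end{Lem}
\begin{proof}
We use induction on the length $M$ of $\beta$. By \eqref{open}, $W(\beta,w)\cap\{z_p\ne0\}\cong\C^*\times W(\beta',w)$. This leaves the point $z=0$, in the case where $P_\beta(0)\in T\dot w$.

For a position $p$ place the blocks
$$\xi^-=\sm{\zeta/2}01{-\zeta/2},\qquad \xi^+=\sm{-\zeta/2}10{\zeta/2}$$
in rows and columns $i_p,i_p+1$. Then $\xi^-b_{i_p}(\zeta)+b_{i_p}(\zeta)\xi^+=0$. Hence the flow
$$(z^-,\zeta,z^+)\mapsto(z^-\cdot e^{s\xi^-},\ \zeta,\ e^{s\xi^+}\cdot z^+),\qquad s\in\C,$$
preserves $B^-P_\beta(z)B^+$. It defines a complete polynomial vector field tangent to $W(\beta,w)$. (Compare the complete Hamiltonian flows in \cite{LY}.)

At $z=0$ the matrices $e^{s\xi^\pm}$ are root elements. Each is moved along the word until it is absorbed at the nearest position with root $-\gamma_p$. So the field equals $\pm\partial_{p'}\pm\partial_{p''}$ at $0$, where $p'<p<p''$ are these nearest positions, and a term is omitted if there is no such position.

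Let $\gamma$ be a positive root, and let $r$ positions have root $\pm\gamma$. Their signs alternate. The $r$ corresponding vectors thus form a tridiagonal matrix with zero diagonal and nonzero neighbouring entries, which has rank $2\lfloor r/2\rfloor$. The number of $\gamma$ for which $r$ is odd is the length of $w$. So our fields span a space of dimension $\dim W(\beta,w)$ at $0$.
\end{proof}

The next proof uses a localization device that goes back to Gromov \cite{Gro}; see also \cite{Kus}.

\begin{Prop}\label{okaprop}
Let $f\colon X\to G$ be a holomorphic map from a finite dimensional reduced Stein space. If $f$ has a continuous lift to $A^\reg$, then it has a holomorphic one.
\end{Prop}
\begin{proof}
Let $Z$ be the part of $A^\reg$ over one Bruhat cell. It is a smooth quasi-affine variety. By \eqref{model}, \eqref{proj} and Lemmas \ref{split}(a) and \ref{fields}, its vertical tangent spaces are spanned by vertical partial fields.

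Let $V$ be such a field, complete on $Z'\subset Z$, with flow $\phi_t$. Let $h$ be a regular function on $Z$ that vanishes outside $Z'$ but not at a given point of $Z'$. Choose $a\geq0$ such that $h^aV$ is regular on $Z$. Put $s(z,t)=\phi_{th(z)^{a+2}}(z)$ if $h(z)\ne0$, and $s(z,t)=z$ otherwise.

Work in coordinates near a zero of $h$. On a ball about $z$ whose radius is a small fixed multiple of $|h(z)|$, we have $|V|=O(|h(z)|^{-a})$. Hence $|s(z,t)-z|=O(|h(z)|^2)$ for bounded $t$. So $s$ is continuous, and it is holomorphic by Riemann's extension theorem. Its derivative in $t$ at $0$ is $h^{a+2}V$. Finitely many of these regular fields span all vertical tangent spaces, and the composition of the corresponding maps $s$ is a spray.

Refine the preimages in $X$ of the Bruhat cells to smooth strata, and apply Theorem \ref{oka} to $f^*A^\reg\to X$.
\end{proof}

\begin{Cor}\label{plus2}
If such a map $f$ has a continuous factorization of length $K\ge2$, then it has a holomorphic factorization of length $K+2$.
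\end{Cor}
\begin{proof}
As in \cite{IK2}, replace $u_1$ by $(u_1v)\cdot I\cdot v^{-1}$. Here $v\in U^-$ is constant and has no zero on its subdiagonal. The new lift lies in $A^\reg$.
\end{proof}

\section{The topology of the fibers}\label{s:top}

From now on
$$d=(N-3)(n-1),\qquad c=2\lceil d/2\rceil-1 .$$
A map is \emph{$k$-connected} if it is bijective on $\pi_i$ for $i<k$ and surjective on $\pi_k$. A map of pairs $(Z,Z')\to(Y,Y')$ is \emph{$k$-cartesian} if the map from $Z'$ to the homotopy fiber product $Z\times^h_YY'$ is $k$-connected.

Let $\Peul$ be the space of pairs consisting of $u\in A$ and a path in $G$ starting at $\Phi(u)$. The end point makes $\Peul$ a fiber bundle over $G$, and the constant paths give an inclusion $A\subset\Peul$ over $G$. Since $A$ is contractible, the fiber $\Peul_g$ is homotopy equivalent to the space of paths from $I$ to $g$, and so to the loop space $\Omega G$. This space is simply connected. The inclusion $F_g\subset\Peul_g$ corresponds to the map $\kappa\colon F_g\to\Omega G$ that sends $u$ to the path $t\mapsto\prod_j(I+t(u_j-I))$.

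\subsection{Chains of flags}

Let $Y$ be the manifold of complete flags in $\C^n$, and let $\ell=\dim Y$. Write $\mathfrak b(y)$ for the Borel subalgebra of $y\in Y$ and $\mathfrak u(y)$ for its nilradical. Let $o_j$ be the flag fixed by $U_j$. To $u\in A$ we attach the flags
$$y_j=u_1\cdots u_{j-1}o_j=u_1\cdots u_jo_j,\qquad 1\le j\le N .$$
Consecutive flags are opposite, $y_1=o_1$ and $y_N=\Phi(u)o_N$.

Let $C\subset Y^{N-2}$ be the open set of all $(y_2,\dots,y_{N-1})$ for which consecutive members of $o_1,y_2,\dots,y_{N-1}$ are opposite. Thus $C\cong U_1\times\dots\times U_{N-2}$. Let $\pi\colon Y^{N-2}\to Y$ be the last projection. Embed $Y$ as a real algebraic submanifold in a Euclidean space, and for a point $x$ of that space put
$$C(x,r)=\{z\in C:|\pi(z)-x|<r\}.$$
The following lemma is of Lefschetz type. The number $n-1$ enters as the least codimension of a proper Springer fiber.

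\begin{Lem}\label{morse}
There is $r_*>0$ such that for almost every $x$, and all $r$ with $\operatorname{dist}(x,Y)<r<r_*$, the pair $(C(x,2r),C(x,r))$ is $d$-connected.
\end{Lem}
\begin{proof}
Put $\rho(y)=|y-x|^2$. For $r_*$ small, the only critical point of $\rho$ on $Y$ with $\rho\le4r_*^2$ is the point nearest to $x$. For almost every $x$, $\rho$ is a Morse function on every $B^-$-orbit in $Y$. Its critical points on these orbits then form a discrete semialgebraic set, so there are finitely many.

Let a map $(D^i,\partial D^i)\to(C(x,2r),C(x,r))$ with $i\le d$ be given. Choose
$$\operatorname{dist}(x,Y)^2<a'<a<r^2<b<b'<4r^2$$
so that $\rho\pi<b$ on the disc and $\rho\pi<a$ on its boundary. Put $\Sigma=\{a'\le\rho\le b'\}\subset Y$. Let $\chi(t)=-e^{-Mt}$, with $M$ so large that the Levi form of $\chi\rho$ has a negative eigenvalue at each point of $\Sigma$.

\emph{Step 1: a compact subvariety.} For $y\in\Sigma$ define $\xi_y\in\mathfrak{sl}_n$ by $d\rho_y(\theta\cdot y)=\operatorname{Re}\operatorname{tr}(\xi_y\theta)$ for $\theta\in\mathfrak{sl}_n$. Then $\xi_y\ne0$. Put
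$$Z=\{(y_2,\dots,y_{N-2},y)\in Y^{N-2}: y\in\Sigma,\ \xi_y\in\mathfrak u(y_j)\text{ for }1\le j\le N-2\}.$$
The condition for $j=1$ says that $y$ is critical on its $B^-$-orbit, so only finitely many $y$ occur. For a nilpotent $\xi$ of Jordan type $\lambda$, the variety $\{y':\xi\in\mathfrak u(y')\}$ has dimension $\sum(i-1)\lambda_i$ \cite{Spa}. If $\xi\ne0$ this is at most $\ell-(n-1)$. So $Z$ is a projective variety of dimension at most $s=(N-3)\ell-d$.

Embed $Y^{N-2}$ in a projective space and choose linear forms $l_0,\dots,l_s$ without common zero on $Z$. Let $\varphi\ge0$ be a smooth function on $Y^{N-2}$ that equals $\log(\sum|l_i|^2/\|\cdot\|^2)$ plus a constant near $Z$. Near $Z$ its Levi form is minus the Fubini--Study form on the kernel of the differential of $[l_0:\dots:l_s]$. This kernel meets $\ker d\pi$ in a subspace $K_z$ of dimension at least $(N-3)\ell-s=d$.

\emph{Step 2: an exhaustion function.} Let $\delta\colon Y^{N-2}\to[0,1]$ be the product, over $1\le j\le N-2$ and $0<k<n$, of the numbers $|\det(y_j^k,y_{j+1}^{n-k})|^2$. Here $y^k$ stands for an orthonormal basis of the $k$-dimensional member of $y$. The function $\delta$ is real analytic, and it is positive exactly on $C$. Locally it is a smooth positive function times the squared modulus of a holomorphic function. So the Levi form of $\log\delta$ is bounded on $C$. For $\epsilon>0$ put
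$$\psi=\chi\rho\pi+\epsilon\varphi-\epsilon^2\log\delta .$$
This is an exhaustion function on $C$, and $\psi\ge\chi\rho\pi$.

We claim that, as $\epsilon\to0$, the critical points of $\psi$ with values in $[\chi(a),\chi(b)]$ approach $Z$. At a critical point $\epsilon^2|\nabla\log\delta|$ is bounded. By the \L ojasiewicz gradient inequality, $|\nabla\log\delta|\ge\delta^{-\vartheta}$ for some $\vartheta>0$ when $\delta$ is small. Hence $\epsilon^2\log\delta\to0$ uniformly on the critical points, and those under consideration lie over $\Sigma$.

Now let $1\le j\le N-2$ and let $\theta\in\mathfrak b(y_j)$ have norm one. Move $y_{j+1},\dots,y_{N-1}$ simultaneously by $e^{t\theta}$. Each consecutive pair of flags is then either fixed or moved as a whole, so the derivative of $\log\delta$ is bounded independently of the point. At a critical point it follows that $d\rho(\theta\cdot y_{N-1})=O(\epsilon)$. At a limit point $\xi_{y_{N-1}}$ is therefore orthogonal to $\mathfrak b(y_j)$, that is, it lies in $\mathfrak u(y_j)$. This proves the claim.

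\emph{Step 3: the index.} At $z$ near $Z$ add to $K_z$ a unit vector tangent to the last factor on which the Levi form of $\chi\rho$ is negative. With respect to this decomposition the Levi form of $\psi$ is bounded above by a form
$$\begin{pmatrix}-c_1\epsilon&O(\epsilon)\\O(\epsilon)&-c_2\end{pmatrix},$$
with $c_1,c_2>0$ independent of $z$ and of small $\epsilon$. So it is negative definite on a complex subspace of dimension $d+1$. A real subspace of it of dimension greater than $d+1$ contains a complex line. Hence the real Hessian has at least $d+1$ negative eigenvalues, and this persists when $\psi$ is perturbed to a Morse function.

Thus $\{\psi\le\chi(b)\}$ arises from $\{\psi\le\chi(a)\}$ by attaching cells of dimension at least $d+1$. These sets lie in $C(x,2r)$ and $C(x,r)$. For small $\epsilon$ they contain the disc and its boundary, respectively. So the disc can be pushed into $C(x,r)$ relative to its boundary.
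\end{proof}

\begin{Lem}\label{global}
For every open $O\subset Y$ the map $\pi\colon(C,C\cap\pi^{-1}O)\to(Y,O)$ is $d$-cartesian.
\end{Lem}
\begin{proof}
Let $i\le d$ and $\alpha_0\colon D^i\to C$. Let $H_t\colon D^i\to Y$ be a homotopy, stationary on $\partial D^i$, from $\pi\alpha_0$ to a map into $O$. It suffices to find a homotopy $\alpha_t$ with $\pi\alpha_t$ uniformly as close to $H_t$ as we wish. Indeed, $\alpha_1(D^i)$ and all $\alpha_t(\partial D^i)$ then lie over $O$. Joining $\pi\alpha_t$ to $H_t$ by short geodesics shows that the relative homotopy class defined by $(\alpha_0,H)$ is trivial.

Take $r_0$ small and put $r_j=4^jr_0$. Triangulate $D^i$ and choose times $t_k$ so that each set $H(\sigma\times[t_k,t_{k+1}])$, for $\sigma$ a simplex, has diameter less than $r_0/10$. Choose points $x_{\sigma,k}$ as in Lemma \ref{morse}, within $r_0/10$ of $H_{t_k}(\sigma)$. We arrange that
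$$\alpha_{t_k}(\sigma)\subset C(x_{\sigma,k},r_j),\qquad \alpha_t(\sigma)\subset C(x_{\sigma,k+1},2r_j)\quad(t_k\le t\le t_{k+1}),$$
where $j=\dim\sigma$. The first condition holds for $k=0$.

To pass from $k$ to $k+1$, use induction on $j$. The homotopy already constructed on $\partial\sigma$ stays in $C(x_{\sigma,k+1},r_j)$, and $\alpha_{t_k}(\sigma)\subset C(x_{\sigma,k+1},2r_j)$. Since $j\le d$, Lemma \ref{morse} extends the homotopy over $\sigma$ as required.
\end{proof}

\begin{Prop}\label{cart}
For a monomial matrix $g$, the map $\Phi\colon(A,\Phi^{-1}(Tg))\to(G,Tg)$ is $d$-cartesian.
\end{Prop}
\begin{proof}
Let $O\cong\C^\ell$ be the set of flags opposite to $go_N$. The map $\operatorname{ev}\colon(G,Tg)\to(Y,O)$, $h\mapsto ho_{N-1}$, is $k$-cartesian for all $k$, because $Tg=gT$ is a deformation retract of a fiber.

The projection $A\to C$ is a homotopy equivalence. It maps $\Phi^{-1}(Tg)$ isomorphically onto $C\cap\pi^{-1}O$. Indeed $(u_1\cdots u_{N-2})^{-1}g\in U_{N-1}U_NT$ exactly when $y_{N-1}\in O$, and then $u_{N-1}$ and $u_N$ are determined.

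Finally, shrinking $u_N$ to $I$ deforms $\Phi(u)o_{N-1}$ to $y_{N-1}$ through flags opposite to $y_N$. So $\operatorname{ev}\circ\,\Phi$ is homotopic, as a map of pairs, to $A\to C\to Y$. Apply Lemma \ref{global}.
\end{proof}

\subsection{The fibers of $\Phi_N$}

\begin{Lem}\label{hofib}
For monomial $g$, the fiber $F_g^\circ$ is homotopy equivalent, by the natural map, to the homotopy fiber of $\Phi\colon A^\circ\cap\Phi^{-1}(Tg)\to Tg$.
\end{Lem}
\begin{proof}
By \eqref{model}, \eqref{proj} and Lemma \ref{split}(b), the manifold $A^\circ\cap\Phi^{-1}(Tg)$ has a finite filtration by closed subvarieties whose differences are products $Tg\times R$, with $\Phi$ the projection. After refining we may assume that each $R$ is smooth and connected.

Pull everything back to the universal cover of $Tg$, which is contractible. We get a manifold $Z$ containing the fiber $F$, and we must show that $F\subset Z$ is a homotopy equivalence. For each stratum $S$, the inclusion $S\cap F\subset S$ is a homotopy equivalence, and $S$ is transversal to $F$.

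Add the strata one at a time. At each step $S$ is a closed submanifold of an open set $Z'\subset Z$. It has a tubular neighbourhood whose trace on $F$ is a tubular neighbourhood of $S\cap F$. So $Z'$ is the homotopy pushout of $Z'\setminus S$ and $S$ along the normal sphere bundle, and compatibly so for $Z'\cap F$. The gluing lemma for homotopy equivalences completes the induction.
\end{proof}

\begin{Lem}\label{codim}
For monomial $g$, the complement of $A^\circ$ has codimension at least $d/2$ in $\Phi^{-1}(Tg)$.
\end{Lem}
\begin{proof}
Suppose that the middle factors preserve $V_J$, and put $V=u_1V_J$. For $1\le j\le N$ the pair $(V,y_j)$ lies in the $G$-orbit of $(V_J,o_j)$ in the product of a Grassmannian and $Y$. Let $k_j$ be the codimension of this orbit, and let $D=|J|(n-|J|)\ge n-1$ be the dimension of the Grassmannian. Opposite Schubert cells through $V_J$ have complementary dimensions, so $k_j+k_{j+1}=D$.

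The flags $y_1$ and $y_N$ are fixed. Hence $V$ varies in a set of dimension at most $D-\max(k_1,k_N)$. For given $V$, the flag $y_j$ varies in a set of codimension $k_j$. The codimension in question is therefore at least
$$k_2+\dots+k_{N-1}+\tfrac12(k_1+k_N)-D=\tfrac12(N-3)D\ge d/2 .\qedhere$$
\end{proof}

Removing a subvariety of codimension at least $k$ from a complex manifold gives a $(2k-1)$-connected inclusion. Combine this with Proposition \ref{cart}, and take homotopy fibers over $Tg$ using Lemma \ref{hofib}. In view of Lemma \ref{codim} and equivariance, we have proved:

\begin{Thm}\label{conn}
For every $g\in G$ the inclusion $F_g^\circ\subset\Peul_g$ is $c$-connected. If $g$ is monomial and the complement of $A^\circ$ in $\Phi^{-1}(Tg)$ has codimension greater than $d/2$ or is empty, then the inclusion is $d$-connected.
\end{Thm}

\section{Unipotent factorization of null-homotopic mappings}\label{s:upper}

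\subsection{Continuous lifts}

We use two known results. By generic triviality \cite[Corollaire 5.1]{Ver}, the target of a morphism of complex varieties has a finite algebraic stratification over whose strata the morphism is a topological fiber bundle. By Artin vanishing for Stein spaces, $H^i(Z,\EuScript F)=0$ for $i>\dim Z$ whenever $Z$ is Stein and the sheaf $\EuScript F$ is locally constant on the strata of an analytic stratification. For this see \cite{HL}, \cite[Chapter 6]{Sch} and the introduction of \cite{Ben}.

\begin{Lem}\label{lift}
Let $m\ge2$. Let $f\colon X\to G$ be either a holomorphic map from a reduced Stein space of complex dimension at most $m$, or a continuous map from a metrizable space of covering dimension at most $m$. Let $E$ be $A^\circ$ or $A^\reg$, with fibers $E_g$. Let $G'\subset G$ be a closed algebraic subset, possibly empty, and put $X'=f^{-1}(G')$.

\textup{(a)} Suppose that $E_g\subset\Peul_g$ is $m$-connected for $g\notin G'$. Then every lift of $f$ to $\Peul$ that sends $X'$ into $E$ is homotopic, through lifts, to a lift into $E$.

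\textup{(b)} Suppose that $E_g$ is $(m-1)$-connected for $g\notin G'$. Then every continuous lift of $f|_{X'}$ to $E$ extends to a continuous lift of $f$ to $E$.
\end{Lem}
\begin{proof}
Choose closed algebraic sets $G'=G_0\subset G_1\subset\dots\subset G_k=G$ such that each $S=G_j\setminus G_{j-1}$ is smooth and $E$ is a fiber bundle over each component of $S$. Put $Z'=f^{-1}(G_{j-1})$ and $Z=f^{-1}(G_j)$. We assume that the problem is solved over $Z'$ and solve it over $Z$.

Since $\Phi|_E$ is a submersion, there is a continuous map $r(u,g)\in E$, defined near the graph of $\Phi|_E$, with $\Phi(r(u,g))=g$ and $r(u,\Phi(u))=u$. In case (b), extend the lift to a map $u$ from a neighbourhood of $Z'$ into $E$, and replace it by $r(u(x),f(x))$. In case (a), write the lift as $(u(x),H(x,t))$, where $H(x,\cdot)$ is constant for $x\in Z'$. Deform it to
$$\bigl(r(u(x),H(x,\lambda(x))),\ H(x,\max(t,\lambda(x)))\bigr),$$
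where $\lambda$ is a cutoff function that equals $1$ near $Z'$ and is supported close to $Z'$. In both cases the problem is now solved on a closed neighbourhood $V$ of $Z'$ in $Z$.

It remains to extend a lift from $V\setminus Z'$ to $Z\setminus Z'$ through a Hurewicz fibration of absolute neighbourhood retracts with $(m-1)$-connected fibers. In case (b) this fibration is $E|_S\to S$. In case (a) it is the space of vertical paths in $\Peul|_S$ that end in $E$, mapped to $\Peul|_S$ by the initial point.

For metrizable spaces of dimension at most $m$ such an extension always exists: by passing to nerves of open covers one reduces to simplicial pairs of dimension at most $m$. In the Stein case, triangulate $(Z,Z')$ and take for $V$ a regular neighbourhood. The fibers are simply connected, and the obstructions lie in the groups
$$H^{i+1}(Z\setminus Z',V\setminus Z';\EuScript L_i)=H^{i+1}(Z;\iota_!\EuScript L_i),\qquad i\ge m.$$
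Here $\EuScript L_i$ is the local system of $i$-th homotopy groups of the fibers, and $\iota_!$ is extension by zero from $Z\setminus Z'$ to $Z$. These groups are zero by Artin vanishing.

In case (a), the homotopy obtained over $Z$ extends to $X$, since $\Peul$ is a fiber bundle whose fibers are absolute neighbourhood retracts.
\end{proof}

\subsection{The two exceptional cases}

In both cases $G'$ will be the closed Bruhat cell $\{g:go_N=o_1\}$. For $n=2$ write $U(z)=\sm1z01$ and $L(z)=\sm10z1$.

\begin{Lem}\label{two}
Let $n=2$ and let $N\ge5$ be odd. Then $A^\reg$ has a holomorphic section over $G'=B^-$. For $g\notin G'$ we have $F_g^\circ=F_g^\reg=F_g$, and $F_g\subset\Peul_g$ is $d$-connected.
\end{Lem}
\begin{proof}
The section is the one from \cite{IK2},
$$\sm a0b{1/a}=L((b-1)/a)\,U(a-1)\,L(1)\,U(1/a-1),$$
followed by identity matrices. If $u\notin A^\circ$, then all factors are lower triangular and $\Phi(u)\in G'$. So Theorem \ref{conn} gives the rest.
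\end{proof}

\begin{Lem}\label{three}
Let $n=3$ and $N=4$. Then $A^\reg$ has a holomorphic section over $G'$, and $F_g^\reg$ is simply connected for $g\notin G'$.
\end{Lem}
\begin{proof}
A matrix $g\in G'$ has zeros above the antidiagonal. Put
$$h=\begin{pmatrix}0&0&g_{13}\\0&g_{22}&1\\g_{31}&g_{22}-1&1\end{pmatrix}.$$
All lower right principal minors of $h$ equal $1$, so $h=u_2u_3$ with $u_2\in U^+$ and $u_3\in U^-$ depending holomorphically on $g$. Also $h^{-1}g\in U^+$. The point $(I,u_2,u_3,h^{-1}g)$ lies in $A^\reg$, because $h_{13}$ and $h_{23}$ are nonzero.

Now let $g\notin G'$ be monomial. Here $d=2$. Suppose first that the flags $y_1=o_1$ and $y_4=go_4$ have the same line or the same plane. Then the permutation of $g$ is a $3$-cycle. Over $Tg$ the middle factors cannot preserve both $V_J$ and $V_{[3]\setminus J}$, since the permutation would then preserve $J$. So $F_g=F_g^\reg$. Moreover, conjugation by $T$ is transitive on $Tg$, so $\Phi^{-1}(Tg)\to Tg$ is a fiber bundle. By Proposition \ref{cart}, $F_g\subset\Peul_g$ is $2$-connected, and $F_g$ is simply connected.

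In the remaining case both the lines and the planes differ. For $J=\{3\}$, $\{2,3\}$, $\{1,3\}$, the space $V$ in the proof of Lemma \ref{codim} is, respectively, the line of $y_1$, the plane of $y_1$, and the span of the lines of $y_1$ and $y_4$. So $V$ is determined by $g$, and the codimension is at least $k_2+k_3=2$. By Theorem \ref{conn}, $F_g^\circ$ is simply connected. It now suffices to show that $F_g^\circ$ is dense in the four-dimensional manifold $F_g^\reg$.

Consider the points of $F_g$ whose middle factors preserve $V_J$. For them $u_1V_J=V$ and $u_4^{-1}V_J=g^{-1}V$ are prescribed. After translating $g$ by $U^-\times U^+$, we may assume that all four factors lie in the stabilizer of $V_J$. Their Levi components lie on a fiber of $\Phi_4$ for $\SL_2(\C)$, which is a curve. Their components in the unipotent radical, which is $\C^2$, depend on four parameters. These satisfy two affine equations, which are independent because the first two factors already span the radical. So the set in question has dimension at most $3$.
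\end{proof}

\subsection{The upper bound}

\begin{Thm}\label{upper}
Let $n\ge2$ and $m\ge1$. Every null-homotopic holomorphic map from a reduced Stein space of dimension at most $m$ into $\SL_n(\C)$ has a holomorphic factorization of length $k(n,m)$. Every null-homotopic continuous map from a normal space of covering dimension at most $m$ has a continuous factorization of this length.
\end{Thm}
\begin{proof}
The case $m=1$ is known, as recalled in the introduction. Let $m\ge2$ and $N=k(n,m)$.

In the topological case we may assume that $X$ is metrizable. Indeed, a null-homotopy is a map from $X$ into the metrizable space of paths in $G$. By Pasynkov's factorization theorem \cite[Section 4.2]{Eng}, it factors through a metrizable space of dimension at most $m$. In the holomorphic case Proposition \ref{okaprop} applies. So in both cases it is enough to find a continuous lift to $A^\reg$.

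For $(n,m)=(2,2)$ and $(3,2)$ use Lemma \ref{lift}(b) together with Lemmas \ref{two} and \ref{three}. In all other cases $d>2\lfloor m/2\rfloor$, so $c\ge m$. A null-homotopy gives a lift to $\Peul$. By Theorem \ref{conn} and Lemma \ref{lift}(a) with $G'=\emptyset$, it can be deformed into $A^\circ$.
\end{proof}

\section{The examples}\label{s:ex}

\subsection{A relation in the cohomology of a fiber}

For $1\le i\le n-1$ let $a_i\in H^{2i}(\Omega G;\mathbb Z)$ be the class obtained by looping the Chern class $c_{i+1}$ twice. It is also defined on families of paths with fixed end points in $\GL_n(\C)$. We recall three classical facts.
\begin{itemize}
\item The class $a_i$ is additive under pointwise products of loops.
\item Its values on $\pi_{2i}(\Omega G)$ are exactly the multiples of $i!$ (Bott).
\item It pulls back to a generator under the adjoint $\CP^i\to\Omega G$ of the standard map $\Sigma\CP^i\to\mathrm{SU}(i+1)\subset G$.
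\end{itemize}

In this section we assume that $N$ is odd if $n=2$. Define $j\ge0$ and $p$ by
$$N=2j+5,\quad p=n-1\qquad\text{or}\qquad N=2j+4,\quad p=\lfloor n/2\rfloor .$$
Put $q=n-1-p$ and $e=2j(n-1)+2p$. Then $e=2\lceil d/2\rceil=c+1$. For a finite complex $Q$ and a map $\mu\colon Q\to\Omega G$ put
$$\eta(\mu)=\sum_{i=1}^{n-1}\mu^*a_i\cdot h^{n-1-i}\in H^{2n-2}(Q\times\CP^q;\Q),$$
where $h$ is the hyperplane class.

This class has the following meaning. Let $\CP^q$ be the space of lines in a subspace of $\C^n$. Applying the loops $\mu$ to the inclusion $\Oeul(-1)\subset\C^n$ gives a nowhere vanishing section of $\operatorname{Hom}(\Oeul(-1),\C^n)$ over $Q\times\CP^q\times S^1$. Its difference class with the inclusion, integrated over $S^1$, is $\pm\eta(\mu)$. To see this, let $\EuScript V$ be the bundle on the suspension of $Q\times S^1$ with clutching map $\mu$. The difference class suspends to $c_n(\EuScript V\otimes\Oeul(1))=\sum c_i(\EuScript V)h^{n-i}$.

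\begin{Lem}\label{relation}
There is $g\in G$ such that $\eta(\kappa s)^{j+1}=0$ for every map $s\colon Q\to F_g$ from a finite complex. For odd $N$ one can take $g=I$.
\end{Lem}
\begin{proof}
\emph{Odd $N$.} Here $q=0$ and $(j+1)(2n-2)=d$. The class $\eta$ depends only on the loops $t\mapsto\kappa(u)(t)e_n$ in $\C^n\setminus0$.

Write $u_i=r_il_i$, where $l_i$ lies in the upper left $\SL_{n-1}(\C)$ and $r_i$ differs from $I$ only in the last row (odd $i$) or the last column (even $i$). Moving the $l_i$ to the right gives $\Phi(u)=r'_1\cdots r'_Nl_1\cdots l_N$, where $r_i'$ has the same shape as $r_i$. The $l_i$ fix $e_n$. So, up to a homotopy depending continuously on $u$, our loop is $t\mapsto\prod_i(I+t(r_i'-I))e_n$.

The $r'_i$ lie in the variety given by $r'_1\cdots r_N'e_n=e_n$. On it $r_1'$ and $r_N'$ are free, and $r_2'$ is determined by $r_3',\dots,r_{N-1}'$. These last matrices range over $\C^d$, subject to the single nontrivial condition that the last coordinate of $r_3'\cdots r'_{N-1}e_n$ is $1$. So $\eta$ is pulled back from a space homotopy equivalent to an affine variety of dimension $d-1$. Such a variety has no cohomology in degree $d$.

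\emph{Even $N$.} Here $n\ge3$. We pass to products of positive matrices; lower bounds for such products were studied by Phillips \cite{Ph2}.

Let $g_0$ be the antidiagonal permutation matrix. Its fixed space has dimension $q+1$, and we take for $\CP^q$ the lines in this space. Put $g=\omega g_0$ with $\omega=(-1)^je^{\sqrt{-1}\theta}$, where $\theta\in\{0,\pi/n\}$ is chosen so that $\det g=1$.

For $r\ge1$ let $D=\operatorname{diag}(r^{n-1},r^{n-3},\dots,r^{1-n})$. Put $v_i=Du_iD^{-1}$ for odd $i$ and $v_i=D^{-1}u_iD$ for even $i$. Since $DgD=g$, every $u\in F_g$ satisfies
$$g=v_1D^2v_2D^{-2}v_3\cdots D^2v_N .$$
Join the successive partial products, starting from the right, by straight segments. This gives a path from $I$ to $g$ in $\GL_n(\C)$, and varying $r$ shows that this family of paths is homotopic to $\kappa$. As $r\to\infty$, all $v_i$ tend to $I$ uniformly on $s(Q)$.

Apply the path to a unit vector $v$ fixed by $g_0$, and project radially to $S^{2n-1}$. Each of the $N-1$ positive matrices $D^{\pm2}$ turns a vector through an angle less than $\pi/2$. For large $r$ we thus get a path from $v$ to $\omega v$ of length less than $(j+\frac85)\pi$. Parametrize it with constant speed.

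Let $\Lambda_v$ be the space of paths from $v$ to $\omega v$ of energy less than $(j+\frac85)^2\pi^2$. The geodesics from $v$ to $\omega v$ have lengths congruent to $j\pi\pm\theta$ modulo $2\pi$. Since $\theta\le\pi/3$, those in $\Lambda_v$ have length less than $(j+1)\pi$. So their index plus nullity is at most $j(2n-2)$. By Morse theory \cite[\S\S16--17]{Mil}, in Bott's form if $\theta=0$, the space $\Lambda_v$ has no cohomology above this degree.

Modulo unit scalars, the spaces $\Lambda_v$ form a bundle $\Lambda$ over $\CP^q$. It has no cohomology above degree $j(2n-2)+2q$, which is less than $(j+1)(2n-2)$. We have constructed a map $Q\times\CP^q\to\Lambda$. Close up all paths by a fixed path of scalars from $\omega$ to $1$. Then the difference class described above is defined on $\Lambda$, and it pulls back to $\pm\eta(\kappa s)$. The lemma follows.
\end{proof}

\subsection{Maps that need many factors}

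We choose a finite simplicial pair $Q'\subset Q$ and a map $\lambda\colon Q\to\Omega G$ such that
\begin{equation}\label{rigid}
\eta(\mu)^{j+1}\ne0\quad\text{for every $\mu\colon Q\to\Omega G$ with }\mu|_{Q'}\simeq\lambda|_{Q'} .
\end{equation}

If $j\ge1$, let $Q=(S^{2n-2})^j\times S^{2p}$ and let $Q'$ be the wedge of the factors. Let $\lambda$ be the pointwise product of maps of the factors on which $a_{n-1}$, respectively $a_p$, is nonzero. With $\sigma_1,\dots,\sigma_j,\sigma$ the fundamental classes of the factors, $\eta(\lambda)$ is a combination of $\sigma_1,\dots,\sigma_j$ and $\sigma h^q$ with nonzero coefficients. So $\eta(\lambda)^{j+1}\ne0$. Restriction to $Q'$ is injective on cohomology up to degree $2n-2$. Hence $\eta(\mu)=\eta(\lambda)$.

If $j=0$ and $p\ge2$, let $Q=\CP^p$ and $Q'=\CP^{p-1}$, and let $\lambda$ be the standard map. Then $\mu$ differs from $\lambda$ by an element of $\pi_{2p}(\Omega G)$ on the top cell. So $\mu^*a_p\equiv\pm1$ modulo $p!$, and $\eta(\mu)\ne0$.

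If $j=0$ and $p=1$, that is, if $e=2$, let $Q=Q'=\CP^1$ with the standard map.

Let $P=Q\cup\operatorname{Cone}(Q')$. It has dimension $e$ in the first two cases and dimension $3$ in the last. Take $g$ from Lemma \ref{relation} and regard $\lambda$ as a family of paths from $I$ to $g$. This family defines a map $\operatorname{Cone}(Q)\to G$. Its restriction $\phi\colon P\to G$ is null-homotopic and equals $g$ on $Q$.

\begin{Lem}\label{nolift}
No map homotopic to $\phi$ relative to $Q$ has a continuous factorization of length $N$.
\end{Lem}
\begin{proof}
A lift $s\colon P\to A$ would send $Q$ into $F_g$. Since $A$ is contractible, the paths obtained by following $s$ along the rays of the cone are homotopic to the straight paths that define $\kappa$, up to a fixed initial path. So $\mu=\kappa s|_Q$ is homotopic to $\lambda$ on $Q'$. Then \eqref{rigid} contradicts Lemma \ref{relation}.
\end{proof}

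We now make the example holomorphic. Realize $P$ as a subcomplex of a standard simplex. Let $X$ be the union of the complex affine spans of the simplices of $P$, and let $X_0$ be the corresponding union for $Q$. Then $X$ is an affine variety of complex dimension $\dim P$. The map $z\mapsto(|z_v|/\sum_w|z_w|)_v$ retracts $(X,X_0)$ onto $(P,Q)$.

The composition of this retraction with $\phi$ is constant on $X_0$. By Theorem \ref{oka} for the product $X\times G$, it is homotopic relative to $X_0$ to a holomorphic map $f\colon X\to G$. The map $f$ is null-homotopic, and by Lemma \ref{nolift} it has no continuous factorization of length $N$.

\begin{Thm}\label{lower}
For $n\ge2$ and $m\ge1$, both $K(n,m,\Ceul)$ and $K(n,m,\Ceul,\Oeul)$ are at least $k(n,m)$. Consequently
$$K(n,m,\Oeul)=K(n,m,\Ceul,\Oeul)=K(n,m,\Ceul)=k(n,m).$$
\end{Thm}
\begin{proof}
A diagonal matrix other than $I$ does not lie in $U^-U^+U^-$. This settles all cases with $k(n,m)=4$. For $(n,m)=(2,2)$ the bounds are proved in \cite[Section 5]{HK} and \cite{HKS}.

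In the other cases put $N=k(n,m)-1\ge4$, which is odd if $n=2$. Then $d\le2\lfloor m/2\rfloor$, so $e\le m$. If $e=2$, then $(n,N)$ is $(2,5)$ or $(3,4)$, and so $m=3$. Hence $\dim P\le m$ in every case. We use the maps $\phi$ and $f$, after multiplying their domains by a Euclidean space to reach dimension $m$. The equalities follow from Theorem \ref{upper}.
\end{proof}

\begin{Rem}\label{convex}
If $m$ is odd, then $e+1\le m$, and we can take for $X$ a convex domain. Let $Q=(S^{2n-2})^j\times S^{2p}$ with $\lambda$ as in the first case, now also for $j=0$. Then \eqref{rigid} holds with $Q'=Q$. A product of spheres embeds as a hypersurface in $\R^{e+1}$. Approximating a defining function, we may assume that $Q$ is the zero set of a polynomial $\rho$ in a closed ball $B\subset\R^{e+1}$.

The pair $(B,Q)$ is homotopy equivalent to $(\operatorname{Cone}(Q),Q)$. So $\lambda$ defines a map $\phi\colon B\to G$, which we may take equal to $g$ near $Q$. Approximate $(g^{-1}\phi-I)/\rho$ uniformly on $B$ by a polynomial matrix $M$. The determinant of $g(I+\rho M)$ has no zeros in a convex neighbourhood of $B$ in $\C^{e+1}$. Divide the first column by it. The resulting holomorphic map into $G$ is homotopic to $\phi$ on $B$ relative to $Q$, so the proof of Lemma \ref{nolift} applies.
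\end{Rem}

\section{Numerical bounds for $\SL_2(\C)$ on irreducible spaces}

In this section $n=2$, so $d=N-3$. The ring $H^*(\Omega G;\Q)$ is the polynomial ring on $a_1$.

\subsection{The upper bound}

For odd $m$ and for $m=2$ we have $k(2,m)=m+3$. Let $m\ge4$ be even and put $N=m+3$, so that $d=m$ and $c=m-1$. Let $f\colon X\to G$ be holomorphic and null-homotopic, with $X$ irreducible of dimension $m$. If $f(X)\subset G'=B^-$, we use the section from Lemma \ref{two}.

Otherwise $X'=f^{-1}(G')$ has dimension at most $c$. Take a lift of $f$ to $\Peul$. By Theorem \ref{conn} and Lemma \ref{lift}(a), its restriction to $X'$ can be deformed into $A^\circ$. Extend this homotopy to $X$. By Lemma \ref{two}, we can apply Lemma \ref{lift}(a) again, now on $X$ and with the set $G'$. This gives a continuous lift to $A^\circ$, and Proposition \ref{okaprop} gives a holomorphic factorization of length $m+3$.

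\subsection{The lower bound}

For $m=1$ take a constant diagonal matrix other than $I$. Let $m\ge2$ and $N=m+2$. Let $f_0=(f_{ab})\colon\C^m\to G$ be the product of the $m$ middle factors.

\subsubsection{The case $m=2k+1$}
Put $w=\sm01{-1}0$ and
$$s(z)=(L(-f_{22}(z)),\ z,\ L(-f_{11}(z)))\in A,\qquad f=w^{-1}\cdot(\Phi\circ s).$$
The map $s$ sends the hypersurface $Z=\{f_{12}=1\}$ isomorphically onto $F_w$. In particular $f=I$ on $Z$. By Lemma \ref{two} the map $\kappa s\colon Z\to\Omega G$ is $2k$-connected, so $a_1^k$ does not vanish on it.

Suppose that $f=\Phi\circ s'$ with $s'$ continuous. Then $s'(Z)\subset F_I$. As $A$ is contractible, both $\kappa s$ and $\kappa s'$ are homotopic on $Z$ to the family of paths $t\mapsto f(tz)$, up to a translation and a fixed initial path. But $a_1^k$ vanishes on $\kappa s'$ by Lemma \ref{relation}, in which now $\eta=a_1$ and $j+1=k$. This is a contradiction.

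\subsubsection{The case $m=2k$}
Let $S=\{g:g_{11}\ne0\}$, which retracts onto $T$. Let $x$ generate $H^3(G,S;\Q)\cong H^3(G;\Q)$. For a map $f$ from a contractible space into $G$, let $\omega_f\in H^2(f^{-1}S;\Q)$ be the unique class with coboundary $f^*x$. It is natural under precomposition. It is unchanged by homotopies of $f$ that do not change $f^{-1}S$. On the fiber $\Omega G$ of the path fibration it is a nonzero multiple of $a_1$.

By Proposition \ref{cart}, the map $\Phi_{m+3}$ is $m$-cartesian over $T$. The product map $Q=(S^2)^k\to\Omega G$, on which $a_1^k\ne0$, therefore lifts up to homotopy to $\Phi_{m+3}^{-1}(T)$. Solving for the last factors gives
$$\Phi_{m+3}^{-1}(T)\cong\C\times\{f_{11}\ne0\},$$
and the subset $\Phi_{m+2}^{-1}(T)\cong\{f_{11}\ne0\}$ is a section. We thus obtain a map $\iota\colon Q\to\{f_{11}\ne0\}\subset\C^m$ such that $\iota^*\omega_{f_0}^k\ne0$ and $f_{11}\iota\colon Q\to\C^*$ is null-homotopic.

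By generic triviality, $f_{11}\colon\C^m\to\C$ is a fiber bundle over a small punctured disc $\Delta$ about $0$. Choose $\epsilon>0$ with $\epsilon f_{11}\iota(Q)\subset\Delta$, and put $f=\operatorname{diag}(\epsilon,\epsilon^{-1})f_0$. Then $\omega_f=\omega_{f_0}$.

Suppose that $f$ has a continuous factorization of length $m+2$, with middle factors $s'\colon\C^m\to\C^m$. The outer factors do not affect the upper left entry. So $f_{11}s'=\epsilon f_{11}$ and $s'^*\omega_{f_0}=\omega_f$. The map $s'\iota$ lies over a null-homotopic map into $\Delta$. It can therefore be deformed into a single fiber of $f_{11}$, which is an affine variety of dimension $m-1$. Hence $\iota^*\omega_{f_0}^k=(s'\iota)^*\omega_{f_0}^k=0$, a contradiction.

We have proved:

\begin{Thm}\label{sl2}
Let $m\ge1$. Every null-homotopic holomorphic map from an irreducible Stein space of dimension $m$ into $\SL_2(\C)$ has a holomorphic factorization of length $m+3$. There is a polynomial map $\C^m\to\SL_2(\C)$ that has no continuous factorization of length $m+2$.
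\end{Thm}

\begin{thebibliography}{CGGS}
\bibitem[Ben]{Ben} O. Benoist, \emph{On the Artin vanishing theorem for Stein spaces}, arXiv:2410.04291.
\bibitem[Bru]{Bru} A. Brudnyi, \emph{On the Bass stable rank of Stein algebras}, Publ. Res. Inst. Math. Sci. 55 (2019).
\bibitem[CGGS]{CGGS} R. Casals, E. Gorsky, M. Gorsky and J. Simental, \emph{Algebraic weaves and braid varieties}, arXiv:2012.06931.
\bibitem[DV]{DV} R. K. Dennis and L. N. Vaserstein, \emph{On a question of M. Newman on the number of commutators}, J. Algebra 118 (1988).
\bibitem[Eng]{Eng} R. Engelking, \emph{Dimension theory}, North-Holland, 1978.
\bibitem[For]{For} F. Forstneri\v c, \emph{The Oka principle for sections of stratified fiber bundles}, Pure Appl. Math. Q. 6 (2010).
\bibitem[Gro]{Gro} M. Gromov, \emph{Oka's principle for holomorphic sections of elliptic bundles}, J. Amer. Math. Soc. 2 (1989).
\bibitem[HL]{HL} H. A. Hamm and L\^e D. T., \emph{Vanishing theorems for constructible sheaves I}, J. Reine Angew. Math. 471 (1996).
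\bibitem[HK]{HK} G. Huang and F. Kutzschebauch, \emph{Parametric factorization of matrices}, arXiv:2512.01071.
\bibitem[HKS]{HKS} G. Huang, F. Kutzschebauch and J. Schott, \emph{Factorization of holomorphic matrices and Kazhdan's property (T)}, arXiv:2207.12057.
\bibitem[IK1]{IK1} B. Ivarsson and F. Kutzschebauch, \emph{Holomorphic factorization of mappings into $\SL_n(\C)$}, Ann. of Math. 175 (2012).
\bibitem[IK2]{IK2} B. Ivarsson and F. Kutzschebauch, \emph{On the number of factors in the unipotent factorization of holomorphic mappings into $\SL_2(\C)$}, Proc. Amer. Math. Soc. 140 (2012); arXiv:1012.1025.
\bibitem[Kus]{Kus} Y. Kusakabe, \emph{Elliptic characterization and localization of Oka manifolds}, Indiana Univ. Math. J. 70 (2021).
\bibitem[Lei]{Lei} J. Leiterer, \emph{On continuous unitriangular matrices on $\R^2$}, arXiv:2611.22213.
\bibitem[LY]{LY} J.-H. Lu and S. Yu, \emph{Bott--Samelson atlases, total positivity, and Poisson structures on some homogeneous spaces}, arXiv:1906.03480.
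\bibitem[Mil]{Mil} J. Milnor, \emph{Morse theory}, Princeton University Press, 1963.
\bibitem[Ph1]{Ph1} N. C. Phillips, \emph{How many exponentials?}, Amer. J. Math. 116 (1994).
\bibitem[Ph2]{Ph2} N. C. Phillips, \emph{Factorization problems in the invertible group of a homogeneous $C^*$-algebra}, Pacific J. Math. 174 (1996).
\bibitem[Sch]{Sch} J. Sch\"urmann, \emph{Topology of singular spaces and constructible sheaves}, Birkh\"auser, 2003.
\bibitem[Spa]{Spa} N. Spaltenstein, \emph{The fixed point set of a unipotent transformation on the flag manifold}, Indag. Math. 38 (1976).
\bibitem[Vas]{Vas} L. N. Vaserstein, \emph{Reduction of a matrix depending on parameters to a diagonal form by addition operations}, Proc. Amer. Math. Soc. 103 (1988).
\bibitem[VSS]{VSS} N. A. Vavilov, A. V. Smolensky and B. Sury, \emph{Unitriangular factorizations of Chevalley groups}, J. Math. Sci. 183 (2012).
\bibitem[Ver]{Ver} J.-L. Verdier, \emph{Stratifications de Whitney et th\'eor\`eme de Bertini--Sard}, Invent. Math. 36 (1976).
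\end{thebibliography}

\end{document}
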